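\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Err}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blow-up for equations of Whitham type]{Finite-time blow-up for equations of Whitham type with dispersion of small positive order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth solutions of the fractional Korteweg--de Vries equation
\[
\partial_t u+u\partial_x u-|D|^\alpha\partial_x u=0,\qquad x\in\R,
\]
can blow up in finite time when $0<\alpha\le\frac15$. This confirms, in that range, the blow-up conjectured by Klein and Saut. Every Schwartz datum of negative energy blows up. So does every nonzero smooth profile of sufficiently large amplitude, and its lifespan is asymptotically equal to the breaking time of the inviscid Burgers equation. The second result holds for a class of inhomogeneous symbols as well. Both follow from a Riccati inequality for the quotient of a corrected energy and the mass, each taken with an exponential weight.
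\end{abstract}

\maketitle

\section{Introduction}
This paper is about the formation of singularities in the initial value problem
\begin{subequations}
\begin{gather}
\partial_t u+u\partial_x u-L(\partial_x u)=0, \label{eq:main}\\
u(0,x)=u_0(x),\quad x\in\R, \label{eq:data}
\end{gather}
\end{subequations}
where $u$ is real and $\widehat{Lf}(\xi)=m(\xi)\widehat f(\xi)$ for a real, even symbol $m$. The sign in front of $L$ is a convention, since $u(t,x)\mapsto-u(t,-x)$ reverses it. Our main example is the fractional Korteweg--de Vries (fKdV) equation, $L=|D|^\alpha$, which is the KdV equation for $\alpha=2$ and the Benjamin--Ono equation for $\alpha=1$. It conserves the $L^2$ norm and the energy
\[
H(u)=\frac12\int_\R u\,|D|^\alpha u\dd x-\frac16\int_\R u^3\dd x,
\]
and it is invariant under $u\mapsto\lambda^\alpha u(\lambda^{1+\alpha}t,\lambda x)$. It is therefore mass-critical for $\alpha=\frac12$ and energy-critical for $\alpha=\frac13$.

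A basic question about \eqref{eq:main} is how much of the behaviour of the Burgers equation survives the addition of weak dispersion. Arnesen \cite{Arn} showed that the lack of uniform continuity of the flow map survives for a broad class of symbols of order less than $2$. For symbols of negative order, blow-up survives too. This was proved in \cite{CCG}, and was refined to wave breaking in \cite{HT,Hur,OP}; the last two papers cover Whitham's original symbol. In those results the dispersive term is a perturbation near the singularity.

For $\alpha>0$ the dispersive term has higher order than the nonlinear one. On the basis of simulations, Klein and Saut \cite{KS} conjectured that fKdV solutions are global for $\alpha>\frac12$ and can blow up for $0<\alpha\le\frac12$; see also \cite{LPS,Hur}. Molinet, Pilod and Vento \cite{MPV} proved global existence for $\alpha>\frac23$. To our knowledge, no blow-up solution has been obtained for any $\alpha\in(0,\frac12)$. The blow-up theorems for related equations, such as \cite{MM,MMR,KMR,Lan,MP}, work near a solitary wave and at or close to the mass-critical exponent. For $\alpha<\frac13$ there are no solitary waves \cite{LPS}.

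We prove two results. For $u_0\in H^\infty(\R)=\bigcap_sH^s(\R)$, let $T(u_0)\in(0,\infty]$ be the lifespan of the smooth solution of \eqref{eq:main}--\eqref{eq:data}. The first result is a counterpart of Glassey's criterion \cite{Gla} for the nonlinear Schr\"odinger equation.

\begin{theorem}[Blow-up for negative energy]\label{thm:energy}
Let $0<\alpha\le\frac15$ and $m(\xi)=|\xi|^\alpha$. If $u_0\in\mathscr S(\R)$ and $H(u_0)<0$, then
\[
T(u_0)<\infty\qquad\text{and}\qquad\int_0^{T(u_0)}\|\partial_xu(t)\|_{L^\infty}\dd t=\infty .
\]
\end{theorem}

The second requires no condition on the sign, shape or energy of the data.

\begin{theorem}[Blow-up and sharp lifespan for large data]\label{thm:large}
Let $0<\alpha\le\frac15$ and let $m\in L^\infty_{loc}(\R)$ be real and even. Suppose that, for some $N,\gamma>0$, the symbol $m$ is smooth on $|\xi|>N$ and satisfies there
\begin{equation}\label{eq:symbol}
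\bigl|\partial_\xi^j\bigl(m(\xi)-|\xi|^\alpha\bigr)\bigr|\le C_j|\xi|^{-\gamma-j},\qquad j=0,1,2,\dots
\end{equation}
Then, for every nonzero $\phi\in H^\infty(\R)$, the lifespan $T(A\phi)$ is finite for all large $A$, and
\[
\lim_{A\to\infty}A\,T(A\phi)=\frac1{\max(-\phi')}.
\]
\end{theorem}

\begin{remark}
Equivalently, the lifespan of the solution of $\partial_tu+u\partial_xu=\varepsilon L(\partial_xu)$ with datum $\phi$ tends to the Burgers breaking time as $\varepsilon\to0^+$. For the KdV equation the solution instead continues past that time as a dispersive shock wave \cite{LL}.
\end{remark}

\begin{remark}
Rescaling one solution from Theorem \ref{thm:energy} gives Schwartz data that tend to zero in every $H^s(\R)$ with $s<\frac12-\alpha$, and whose lifespans tend to zero. Hence fKdV has no local well-posedness theory with persistence of regularity in these spaces. They include the energy space $H^{\alpha/2}(\R)$.
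\end{remark}

Besides $|\xi|^\alpha$, condition \eqref{eq:symbol} admits symbols such as $(1+\xi^2)^{\alpha/2}$ and $(\xi\coth\xi)^\alpha$. Our results do not settle the whole conjecture, since the range $\frac15<\alpha<\frac12$ is left open. The bound $\frac15$ is needed only in Lemma \ref{lem:static}. We also do not describe the singularity, and in particular we do not show that the amplitude becomes unbounded.

The idea of the proof is as follows. Linear waves travel to the left, while a solution of negative energy has its centre of mass moving to the right. We measure the mass $M$ and minus the energy $E$ with a weight that grows exponentially to the right, and show that $R=E/M$ satisfies $\dot R\gtrsim R^2$ when $R>0$, up to small errors. With $\rho=\frac12u^2$ and $p=|D|^\alpha u$, the flux of $E$ is $\frac12(\rho-p)(\rho-(1+\alpha)p)$. This narrowly fails to be nonnegative. We repair it by adding to $E$ a multiple of a weighted version of $\iint_{y<x}u(y)\rho(x)\dd y\dd x$. The repair produces a nonlocal cubic term, which we bound with a good explicit constant by means of the Haar wavelet. Finally, exponential weights are incompatible with the slowly decaying kernel of $L$, so we move the tail of that kernel into a smooth background solution.

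Several ingredients come from earlier work. Comparing the velocities of mass and energy is Tao's idea \cite{Tao}. He used it for defocusing generalized KdV equations, and Kim and Kwon \cite{KK} adapted it to the defocusing generalized Benjamin--Ono equation. One-sided exponential weights go back to Kato \cite{Kato}, and monotonicity of weighted mass and energy is central to the work of Martel, Merle and Rapha\"el \cite{MM,MMR}. The correction term is an interaction functional of the kind used for scalar conservation laws \cite{GP}, and it expresses Tartar's div--curl relation \cite{Tar}. The last step in the proof of Theorem \ref{thm:large} is based on Lax's variational formula \cite{Lax}.

Section \ref{sec:prelim} collects the local theory and removes the tail of the kernel. Section \ref{sec:mono} establishes the monotonicity formula. Theorem \ref{thm:energy} is deduced from it in Section \ref{sec:energy}, and Theorem \ref{thm:large} in Section \ref{sec:large}.

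\section{Preliminaries}\label{sec:prelim}
From now on $\alpha\in(0,\frac15]$ is fixed and all functions are real. Integrals without limits are over $\R$. A prime denotes a spatial derivative and a dot a time derivative. We use the classical local theory in the following form. The references treat $f=0$, and their energy method applies unchanged with a smooth force.

\begin{theorem}[\cite{ABFS,EP}, see also {\cite[Section 2]{Arn}}]\label{thm:local}
Let $m$ be real, even, locally bounded and of at most polynomial growth. For $u_0\in H^\infty$ and $f\in C([0,S];H^\infty)$, the equation $\partial_tu+uu'-Lu'=f$ has a unique local solution with $u(0)=u_0$ that is continuous with values in $H^\infty$. It can be continued within $[0,S]$ as long as $\int_0^t\|u'\|_{L^\infty}\dd\tau$ stays bounded. If $f=0$, its $L^2$ norm is constant.
\end{theorem}

In particular, the Burgers solution with datum $z_0\in H^\infty$ is smooth for $t<1/\max(-z_0')$. Such solutions are stable under small dispersion.

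\begin{lemma}\label{lem:stab}
Let $\bar z\in C([0,S];H^\infty)$ solve $\partial_t\bar z+\bar z\bar z'=0$. Let $L_n$ have real, even symbols $m_n$ with $\sup_\xi|m_n(\xi)|/(1+|\xi|)\to0$, and let $f_n\in C([0,S];H^\infty)$ tend to $0$ in $C([0,S];H^3)$. If $y_n(0)\in H^\infty$ tends to $\bar z(0)$ in $H^3$, then the solutions of $\partial_ty_n+y_ny_n'-L_ny_n'=f_n$ exist on $[0,S]$ for large $n$ and tend to $\bar z$ in $C([0,S];H^3)$.
\end{lemma}
\begin{proof}
The difference $d=y_n-\bar z$ solves $\partial_td+dd'+(\bar zd)'-L_nd'=L_n\bar z'+f_n$. As $L_n\partial_x$ is skew-adjoint,
\[
\frac{\mathrm d}{\mathrm dt}\|d\|_{H^3}\le C\bigl(\|\bar z\|_{H^4}+\|d\|_{H^3}\bigr)\|d\|_{H^3}+\|L_n\bar z'+f_n\|_{H^3}.
\]
The last term tends to zero uniformly. Gr\"onwall's inequality and Theorem \ref{thm:local} give the result.
\end{proof}

For $0<\beta<1$ we have
\begin{equation}\label{eq:cbeta}
|D|^\beta f(x)=c_\beta\int\frac{f(x)-f(x+y)}{|y|^{1+\beta}}\dd y,\qquad\frac1{c_\beta}=\frac2\beta\,\Gamma(1-\beta)\cos\frac{\pi\beta}2 .
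\end{equation}
Let $k\in C^1(\R\setminus\{0\})$ be even and vanish for $|y|\ge1$. We call
\[
\Lambda f(x)=\int k(y)\bigl(f(x)-f(x+y)\bigr)\dd y
\]
a \emph{short-range operator of size $\sigma$} if, for some $\nu\in(0,\sigma]$,
\begin{equation}\label{eq:size}
k(y)=\nu c_\alpha|y|^{-1-\alpha}+k_0(y),\qquad\int\bigl(|k_0(y)|+|yk_0'(y)|\bigr)\dd y\le\sigma .
\end{equation}
Such an operator is symmetric, and $\Lambda-\nu|D|^\alpha$ has norm at most $2\sigma$ on $L^2$. Put
\[
k_1(y)=-yk'(y),\qquad k_2=|y|\bigl(|k|+|k_1|\bigr)+|k_1-(1+\alpha)k| .
\]
Then $k_2$ is supported in $[-1,1]$, and $\int k_2\le C\sigma$ by \eqref{eq:size}. With $x_-=x-\tau y$ and $x_+=x+(1-\tau)y$, we define
\begin{align*}
\mathcal Nf(x)&=\int k_2(y)\bigl(|f(x)|+|f(x+y)|\bigr)\dd y,\\
J(f)(x)&=\frac12\int_0^1\!\!\int k_1(y)\bigl(f(x)^2-f(x_-)f(x_+)\bigr)\dd y\dd\tau .
\end{align*}

\begin{lemma}\label{lem:comm}
Let $f\in H^\infty$ and $a\in C^\infty$, and set $a^*(x)=\sup_{|y|\le1}(|a'|+|a''|)(x+y)$. Then, pointwise,
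\begin{equation}\label{eq:comm}
\bigl|[\Lambda,a]f\bigr|+\bigl|[\Lambda,a]f'-\alpha a'\Lambda f\bigr|+\bigl|([\Lambda,a]f)'-\alpha a'\Lambda f\bigr|\le Ca^*\mathcal Nf .
\end{equation}
If $a$ and $a'$ are bounded, then
\begin{equation}\label{eq:flux}
\int af\Lambda f'\dd x=-\int a'J(f)\dd x .
\end{equation}
\end{lemma}
\begin{proof}
We have $[\Lambda,a]f(x)=\int k(y)(a(x)-a(x+y))f(x+y)\dd y$. This bounds both $[\Lambda,a]f$ and $[\Lambda,a']f$ by $a^*\mathcal Nf$. Integration by parts in $y$ gives
\[
[\Lambda,a]f'(x)=\int\partial_y\bigl[k(y)(a(x+y)-a(x))\bigr]\bigl(f(x+y)-f(x)\bigr)\dd y .
\]
By Taylor's formula the first factor is
\[
a'(x)(k-k_1)+O(a^*k_2)=-\alpha a'(x)k+O(a^*k_2).
\]
Since $([\Lambda,a]f)'=[\Lambda,a]f'+[\Lambda,a']f$, we obtain \eqref{eq:comm}.

Integrating by parts and using that $k'$ is odd, we also find
\[
\Lambda f'(x)=\int k'(y)\Bigl(\tfrac12\bigl(f(x+y)-f(x-y)\bigr)-yf'(x)\Bigr)\dd y .
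\]
The integral in $x$ of $af$ times the large bracket equals
\[
\frac12\int\Bigl(ya'f^2-\bigl(a(x+y)-a(x)\bigr)f(x)f(x+y)\Bigr)\dd x
=\frac y2\int_0^1\!\!\int a'(x)\bigl(f(x)^2-f(x_-)f(x_+)\bigr)\dd x\dd\tau .
\]
This proves \eqref{eq:flux}.
\end{proof}

Our main estimates concern the equation
\begin{equation}\label{eq:w}
\partial_tw+\bigl(zw+\tfrac12w^2-\Lambda w\bigr)'=0,
\end{equation}
where $\Lambda$ is short-range and the drift $z$ is the sum of a constant and a function in $C([0,S];H^\infty)$. This equation preserves fast decay on the right.

\begin{lemma}\label{lem:decay}
Let $w\in C([0,S];H^\infty)$ solve \eqref{eq:w}. Suppose that $w(0)$ is nonzero and vanishes for all large positive $x$. Then $w(t)\neq0$ for all $t$, and $e^{\lambda x}\partial_x^jw$ and $e^{\lambda x}\partial_x^j\partial_tw$ are bounded on $[0,S]\times\R$ for all $\lambda\ge0$ and $j\ge0$.
\end{lemma}
\begin{proof}
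If $a=a(x)$ and $a'$ are bounded, then by \eqref{eq:flux}
\[
\frac{\mathrm d}{\mathrm dt}\int aw^2=\int(a'z-az')w^2+\frac23\int a'w^3-2\int a'J(w).
\]
The choice $a=1$ shows that $w(t)\ne0$. Next take $a=e^{\lambda x}/(1+\eta e^{\lambda x})$ with $\eta>0$, so that $0\le a'\le\lambda a$ and $|a''|\le\lambda^2a$. For $|y|\le1$, the inequality $2w(x_-)w(x_+)\le w(x_-)^2+w(x_+)^2$ and a change of variables give
\[
-\int a'(x)\bigl(w(x)^2-w(x_-)w(x_+)\bigr)\dd x\le C_\lambda|y|\int aw^2 .
\]
The left side is also at most $C_\lambda\int aw^2$ in absolute value. Both $|y|k_1$ and the negative part of $k_1$ are integrable. Hence $\frac{\mathrm d}{\mathrm dt}\int aw^2\le C\int aw^2$ with $C$ independent of $\eta$. Letting $\eta\to0$, we see that $\int e^{\lambda x}w^2$ is bounded on $[0,S]$ for every $\lambda\geq 0$. Interpolation with the $H^\infty$ bounds on unit intervals gives the claim for $\partial_x^jw$. The equation then gives it for $\partial_x^j\partial_tw$.
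\end{proof}

The next lemma reduces \eqref{eq:main} with small dispersion to \eqref{eq:w}. The only uniform bound it asks of the solutions is the conserved $L^2$ norm.

\begin{lemma}\label{lem:split}
Let $m$ be as in Theorem \ref{thm:large} and let $\nu_n\to0^+$. Let $u_n\in C([0,S];H^\infty)$ solve $\partial_tu_n+u_nu_n'=\nu_nLu_n'$, with $u_n(0)$ bounded in $L^2$. Let $\bar z\in C([0,S];H^\infty)$ solve the Burgers equation, and let $z_n^0\in H^\infty$ tend to $\bar z(0)$ in $H^3$. Then, for large $n$, there are short-range operators $\Lambda_n$ of size $O(\nu_n)$, drifts $z_n$, and corresponding solutions $w_n\in C([0,S];H^\infty)$ of \eqref{eq:w}, such that $w_n(0)=u_n(0)-z_n^0$ and
\begin{equation}\label{eq:split}
\sup_{[0,S]}\bigl(\|z_n-\bar z\|_{W^{2,\infty}}+\|u_n-w_n-\bar z\|_{L^2}\bigr)\to0 .
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $\gamma<1$. Write $m=|\xi|^\alpha+m_1+m_2$ with $m_1,m_2$ even, $m_1$ bounded and compactly supported, and $m_2$ a smooth symbol of order $-\gamma$. The convolution kernel $\check m_2$ is smooth away from the origin and rapidly decreasing with all its derivatives. Moreover $|\check m_2(y)|+|y\check m_2'(y)|\le C|y|^{\gamma-1}$; see \cite[Chapter VI, \S4]{Ste}.

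Let $\kappa=c_\alpha|y|^{-1-\alpha}-\check m_2$, and let $\chi\in C_0^\infty(-1,1)$ be even and equal to $1$ near $0$. Then
\[
L=\Lambda^0+b+\mathcal R .
\]
Here $\Lambda^0$ is the short-range operator with kernel $\chi\kappa$, $b$ is a constant, and $\mathcal Rf=m_1(D)f-((1-\chi)\kappa)*f$ is bounded from $L^2$ to every $H^s$. Let $y_n$ solve
\[
\partial_ty_n+y_ny_n'-\nu_n(\Lambda^0+b)y_n'=\nu_n(\mathcal Ru_n)',\qquad y_n(0)=z_n^0 .
\]
The right side is $O(\nu_n)$ in $H^3$, by conservation of $\|u_n\|_{L^2}$. So $y_n\to\bar z$ in $C([0,S];H^3)$ by Lemma \ref{lem:stab}. Now take $w_n=u_n-y_n$, $z_n=y_n-\nu_nb$ and $\Lambda_n=\nu_n\Lambda^0$.
\end{proof}

\section{The monotonicity formula}\label{sec:mono}
In this section $w$ is a solution of \eqref{eq:w} on $[0,S]$ as in Lemma \ref{lem:decay}, and $\Lambda$ has size $\sigma$. We use a weight $\mu=e^\Phi$, where $\Phi(t,x)$ is smooth. We assume that, for some $B\ge1$,
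\begin{equation}\label{eq:hyp}
B^{-1}\le\Phi'\le B,\qquad|z'|+|z''|+\sum_{j=2}^4|\partial_x^j\Phi|+\sum_{j=0}^2\bigl|\partial_x^j(\partial_t\Phi+z\Phi')\bigr|\le\sigma .
\end{equation}
For Theorem \ref{thm:energy} the case $\mu=e^x$ suffices. Set
\[
\rho=\tfrac12w^2,\qquad p=\Lambda w,\qquad\Psi(t,x)=\int_{-\infty}^x\mu''w\dd y,
\]
and define
\[
M=\int\mu\rho,\qquad E_0=\int\mu'\Bigl(\frac16w^3-\frac12wp\Bigr),\qquad I=\int\rho\Psi,\qquad E=E_0+\frac{3\alpha}4I .
\]
By Lemma \ref{lem:decay} these are $C^1$ functions of $t$, we have $M>0$, and the integrations by parts below are justified. In this section constants depend only on $\alpha$ and $B$ unless indicated, and $\sigma$ is small in terms of $\alpha$ and $B$.

\begin{proposition}\label{prop:mono}
There are $\sigma_0,\delta,C_0>0$, depending only on $\alpha$ and $B$, such that if $\sigma\le\sigma_0$, then
\begin{equation}\label{eq:mono}
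\dot E-c\dot M-\tfrac32c\,(E-cM)\ge(\delta c^2-C_0\sigma^2)M
\end{equation}
for every $t\in[0,S]$ and every number $c\ge0$.
\end{proposition}

The proof has three steps. We prove an inequality without weights, transfer it to the weight $\mu$, and then compute the time derivatives. The quadratic form that will appear is
\[
Q(p,\rho,r)=(1+\alpha)p^2-\Bigl(2-\frac\alpha2\Bigr)p\rho+\Bigl(1+\frac\alpha2\Bigr)\rho^2+\frac{5+2\alpha}3\,pr-\frac{14}9\,\rho r+\Bigl(\frac23-\frac{3\alpha}8\Bigr)r^2 .
\]
Let $J_\alpha(f)$ be defined like $J(f)$, with $k_1$ replaced by $(1+\alpha)c_\alpha|y|^{-1-\alpha}$.

\begin{lemma}\label{lem:static}
There is $\delta_0=\delta_0(\alpha)>0$ with the following property. Let $f$ have compact support and bounded variation, let $\nu>0$ and $v\ge0$, and put $(p,\rho,r)=(\nu|D|^\alpha f,\frac12f^2,vf)$. Then
\[
\int Q(p,\rho,r)-\frac{3\alpha}2\,\nu\int fJ_\alpha(f)\ge\delta_0\int(p^2+\rho^2+r^2).
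\]
\end{lemma}
\begin{proof}
Since $f$ is bounded and $\|f(\cdot+y)-f\|_{L^1}\le C\min(1,|y|)$, we have $f\in H^\alpha$, and the integrals converge. Introduce the even functions
\[
P_2(y)=\int f(x)f(x+y)\dd x,\qquad P_3(y)=\int_0^1\!\!\int f(x_-)f(x)f(x_+)\dd x\dd\tau .
\]
By \eqref{eq:cbeta} and the definition of $J_\alpha$, we have for $0<\beta<1$
\begin{equation}\label{eq:P}
\bigl\||D|^{\beta/2}f\bigr\|_{L^2}^2=2c_\beta\int_0^\infty\frac{P_2(0)-P_2(y)}{y^{1+\beta}}\dd y,\qquad
\int fJ_\alpha(f)=(1+\alpha)c_\alpha\int_0^\infty\frac{P_3(0)-P_3(y)}{y^{1+\alpha}}\dd y .
\end{equation}
For $j=2,3,4$ let $F_j(h)=\int\bigl(\frac1h\int_x^{x+h}f\bigr)^j\dd x$, with $F_j(0)=\int f^j$. The distance between two independent uniform points of $[0,1]$ has density $2(1-t)$. For three such points, the distance between the outer two has density $6t(1-t)$, and the middle one is uniform between them. Therefore
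\begin{equation}\label{eq:F}
F_2(h)=\int_0^12(1-t)P_2(th)\dd t,\qquad F_3(h)=\int_0^16t(1-t)P_3(th)\dd t .
\end{equation}

Let $a+d$ and $a-d$ be the averages of $f$ over $[x,x+h]$ and $[x-h,x]$. Thus $a=a(x,h)$ is the average over $[x-h,x+h]$, and $d=d(x,h)$ is a Haar coefficient. Expanding $\frac12((a+d)^j+(a-d)^j)-a^j$, we see that $F_j(h)-F_j(2h)$ equals
\[
\int d^2\dd x,\qquad\int3ad^2\dd x,\qquad\int(6a^2d^2+d^4)\dd x
\]
for $j=2,3,4$, respectively. Since $F_j(0)-F_j(h)=O(h)$ and $F_j(h)=O(1/h)$, we also have
\begin{align*}
\int_0^\infty\frac{F_j(h)-F_j(2h)}h\dd h&=F_j(0)\log2,\\
\int_0^\infty\frac{F_j(h)-F_j(2h)}{h^{1+\beta}}\dd h&=(2^\beta-1)\int_0^\infty\frac{F_j(0)-F_j(h)}{h^{1+\beta}}\dd h .
\end{align*}
Consider the positive measure $\mathrm d\omega=d(x,h)^2\dd x\dd h/(h\log2)$ on $\R\times(0,\infty)$. The first identity gives
\begin{equation}\label{eq:mom1}
\int\mathrm d\omega=\int f^2,\qquad\int a\dd\omega=\frac13\int f^3,\qquad\int a^2\dd\omega\le\frac16\int f^4 .
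\end{equation}
The second, together with \eqref{eq:P} and \eqref{eq:F}, gives
\begin{equation}\label{eq:mom2}
\int h^{-\beta}\dd\omega=b_\beta\bigl\||D|^{\beta/2}f\bigr\|_{L^2}^2,\qquad\int h^{-\alpha}a\dd\omega=\frac{2b_\alpha}{3+\alpha}\int fJ_\alpha(f),
\end{equation}
where
\[
b_\beta=\frac{2^\beta-1}{(1+\beta)(2+\beta)c_\beta\log2}=\frac{2^\beta-1}{\beta\log2}\cdot\frac{2\,\Gamma(1-\beta)\cos(\pi\beta/2)}{(1+\beta)(2+\beta)} .
\]

Evaluating the first integral in \eqref{eq:mom2} by Plancherel's theorem instead, we find that $b_\beta\log2=\int_0^\infty(1-\cos h)^2h^{-3-\beta}\dd h$. So $\log b_\beta$ is convex in $\beta$, and $b_{2\alpha}/b_\alpha^2$ is nondecreasing in $\alpha$. From $\Gamma(\frac45)=1.16422\ldots$ and $\Gamma(\frac35)=1.48919\ldots$ we get $b_{1/5}>0.899$ and $b_{2/5}<0.827$. Hence
\begin{equation}\label{eq:ratio}
b_{2\alpha}\le\tfrac{41}{40}\,b_\alpha^2 .
\end{equation}

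Put $s=\frac{3+\alpha}{4b_\alpha}\,\nu h^{-\alpha}$. Note that $\frac{3+\alpha}4\le\frac45$ and $\int pf\ge0$. By \eqref{eq:mom2} and \eqref{eq:ratio},
\[
2\int sa\dd\omega=\nu\int fJ_\alpha(f),\qquad\int s\dd\omega\le\frac45\int pf,\qquad\int s^2\dd\omega\le\frac{82}{125}\int p^2 .
\]
Expanding $\int(s-a+\frac v2)^2\dd\omega\ge0$ and using \eqref{eq:mom1}, we obtain
\[
\nu\int fJ_\alpha(f)\le\int\Bigl(\frac{82}{125}p^2+\frac23\rho^2+\frac45pr-\frac23\rho r+\frac14r^2\Bigr).
\]
The left side in the lemma is therefore at least $\int Q_1(p,\rho,r)$, where
\begin{align*}
Q_1={}&\Bigl(1+\frac{2\alpha}{125}\Bigr)p^2-\Bigl(2-\frac\alpha2\Bigr)p\rho+\Bigl(1-\frac\alpha2\Bigr)\rho^2\\
&+\Bigl(\frac53-\frac{8\alpha}{15}\Bigr)pr-\Bigl(\frac{14}9-\alpha\Bigr)\rho r+\Bigl(\frac23-\frac{3\alpha}4\Bigr)r^2 .
\end{align*}
Completing the square in $\rho$ gives
\begin{align*}
\Bigl(1-\frac\alpha2\Bigr)Q_1={}&\Bigl[\Bigl(1-\frac\alpha2\Bigr)\rho-\Bigl(1-\frac\alpha4\Bigr)p-\Bigl(\frac79-\frac\alpha2\Bigr)r\Bigr]^2+\frac{\alpha(32-141\alpha)}{2000}\,p^2\\
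&+\Bigl(\frac19+\frac\alpha{45}+\frac{\alpha^2}{60}\Bigr)pr+\Bigl(\frac5{81}-\frac{11\alpha}{36}+\frac{\alpha^2}8\Bigr)r^2 .
\end{align*}
The last three coefficients are positive for $0<\alpha\le\frac15$, because $\frac{141}5<32$ and $\frac{11}{180}<\frac5{81}$. Since $\int pr\ge0$, we may drop that term after integration. The remaining form is positive definite.
\end{proof}

We return to the solution $w$. Write $\theta=\Phi'$, and let $\|\cdot\|$ be the norm of $L^2(\mu\dd x)$. By \eqref{eq:hyp},
\begin{equation}\label{eq:mu}
\partial_x^j\mu=\theta^j\mu\,(1+O(\sigma))\quad(1\le j\le4),\qquad\mu(x+y)\le C\mu(x)\quad(|y|\le1).
\end{equation}
In particular $\|\mathcal Nw\|\le C\sigma\|w\|$. Given $v\ge0$, we set
\[
r=\frac{vw}\theta,\qquad G^2=\|p\|^2+\|\rho\|^2+v^2\|w\|^2,\qquad\Err=\sigma\|w\|\bigl(G+\sigma\|w\|\bigr).
\]
The quantity $\Err$ will bound the lower-order errors. For example, $\sigma\int\mu|w|^3\le2\Err$.

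\begin{lemma}\label{lem:weighted}
There are $\delta_1,C>0$ such that, for every $v\ge0$,
\[
\int\mu''Q(p,\rho,r)-\frac{3\alpha}2\int\mu''wJ(w)\ge\delta_1G^2-C\Err .
\]
\end{lemma}
\begin{proof}
Fix $t$, and let $\eta\in(0,1]$ be chosen later. For $b\in\R$ put
\[
\zeta_b(x)=\mathbf 1_{[b,b+\eta]}(x)\Bigl(\frac{\mu''(x)}{\mu''(b)}\Bigr)^{1/3},\qquad f_b=\zeta_bw,\qquad
(p_b,\rho_b,r_b)=\Bigl(\nu|D|^\alpha f_b,\ \frac12f_b^2,\ \frac{vf_b}{\theta(b)}\Bigr),
\]
with $\nu$ from \eqref{eq:size}. We apply Lemma \ref{lem:static} to each $f_b$, with $v/\theta(b)$ in place of $v$, and then take the average $\langle F\rangle=\eta^{-1}\int F(b)\mu''(b)\dd b$. The set of $b$ for which $[b,b+\eta]$ contains exactly one of $x$ and $x+y$ has measure at most $2|y|$. Together with \eqref{eq:mu}, this shows that
\begin{equation}\label{eq:zeta}
0\le\zeta_b\le C,\qquad\langle\zeta_b(x)^3\rangle=\mu''(x),\qquad\bigl\langle|\zeta_b(x+y)-\zeta_b(x)|\bigr\rangle\le C_\eta|y|\mu(x)\quad(|y|\le1).
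\end{equation}

We first treat the quadratic terms. We have
\[
p_b-\zeta_bp=[\Lambda,\zeta_b]w+(\nu|D|^\alpha-\Lambda)f_b .
\]
By Minkowski's inequality, \eqref{eq:zeta} and $\alpha<\frac12$,
\[
\bigl\langle\|p_b-\zeta_bp\|_{L^2}^2\bigr\rangle^{1/2}\le C_\eta\|w\|\int|k(y)||y|^{1/2}\dd y+C\sigma\|w\|\le C_\eta\sigma\|w\| .
\]
For $x\in[b,b+\eta]$, each of $\zeta_b(x)$, $\theta(b)/\theta(x)$ and $\mu''(b)/\mu''(x)$ is $1+O(\eta)$. For the form $\widetilde Q=Q-\delta_0(p^2+\rho^2+r^2)$ we therefore get
\[
\Bigl\langle\int\widetilde Q(p_b,\rho_b,r_b)\Bigr\rangle\le\int\mu''\widetilde Q(p,\rho,r)+C\eta G^2+C_\eta\Err .
\]

We turn to the cubic term. By \eqref{eq:size}, $\bigl|\nu\int f_bJ_\alpha(f_b)-\int f_bJ(f_b)\bigr|\le\sigma\|f_b\|_{L^3}^3$. By \eqref{eq:zeta},
\[
\bigl|\langle\zeta_b(x_-)\zeta_b(x)\zeta_b(x_+)\rangle-\mu''(x)\bigr|\le C_\eta|y|\mu(x)\qquad(|y|\le1).
\]
Since $\int|yk_1|\le C\sigma$, H\"older's inequality yields
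\[
\Bigl|\Bigl\langle\nu\int f_bJ_\alpha(f_b)\Bigr\rangle-\int\mu''wJ(w)\Bigr|\le C_\eta\sigma\int\mu|w|^3\le C_\eta\Err .
\]
The left side in the lemma is thus at least $\delta_0\int\mu''(p^2+\rho^2+r^2)-C\eta G^2-C_\eta\Err$. The integral here is comparable to $G^2$, so it remains to fix $\eta$ small.
\end{proof}

\begin{lemma}\label{lem:deriv}
We have
\begin{align}
\dot M&=\int\mu'\Bigl(\frac23\rho-\frac{1+\alpha}2p\Bigr)w+O(\sigma\|w\|^2),\label{eq:dM}\\
\dot E_0&=\frac12\int\mu''(\rho-p)\bigl(\rho-(1+\alpha)p\bigr)+O(\Err),\label{eq:dE}\\
\dot I&=\int\mu''\Bigl(\frac13\rho^2+p\rho-wJ(w)\Bigr)+\int\rho(x)\int_{-\infty}^x\mu'''\rho\dd y\dd x+O(\Err).\label{eq:dI}
\end{align}
\end{lemma}
\begin{proof}
Let $\D=\partial_t+z\partial_x$ and $g=\rho-p$. We use the identity $\frac{\mathrm d}{\mathrm dt}\int F=\int(\D+z')F$. By \eqref{eq:w},
\[
(\D+z')w=-g',\qquad(\D+z')\rho=-wg'-z'\rho .
\]
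Differentiating $\D\mu=\mu\D\Phi$ twice in $x$ and using \eqref{eq:hyp}, we get $|\D\mu|+|\D\mu'|+|\D\mu''|\le C\sigma\mu$.

It follows that $\dot M=\frac13\int\mu'w^3+\int\mu w\Lambda w'+O(\sigma\|w\|^2)$. By the symmetry of $\Lambda$ and \eqref{eq:comm},
\[
2\int\mu w\Lambda w'=-\int w\bigl(\mu'p+([\Lambda,\mu]w)'\bigr)=-(1+\alpha)\int\mu'wp+O(\sigma\|w\|^2).
\]
This proves \eqref{eq:dM}.

Next, $\D p=\Lambda\D w-[\Lambda,z]w'$, and hence
\[
\dot E_0=\int\Bigl(\mu'g-\frac12[\Lambda,\mu']w\Bigr)\D w+\frac12\int\mu'w\,[\Lambda,z]w'+\int(\D\mu'+z'\mu')\Bigl(\frac16w^3-\frac12wp\Bigr).
\]
By \eqref{eq:comm} and \eqref{eq:hyp}, the last two integrals are $O(\Err)$. So is the contribution of the term $-z'w$ in $\D w=-g'-z'w$. The term $-g'$ contributes
\[
\frac12\int\mu''g^2-\frac12\int g\,([\Lambda,\mu']w)'=\frac12\int\mu''g\,(g-\alpha p)+O(\Err),
\]
again by \eqref{eq:comm}. This proves \eqref{eq:dE}.

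Finally,
\[
\D\Psi=\int_{-\infty}^x(\D+z')(\mu''w)\dd y=-\mu''g+\int_{-\infty}^x\bigl(\mu'''g+w\D\mu''\bigr)\dd y,
\]
and \eqref{eq:flux} with $a=\Psi$ gives $-\int\Psi wg'=\int\mu''\bigl(\frac43\rho^2-wJ(w)\bigr)$. Adding the two contributions, we obtain \eqref{eq:dI} with the error $\int\rho W$, where
\[
W(x)=-z'\Psi+\int_{-\infty}^xw\D\mu''\dd y-\int w\,\Lambda\bigl(\mathbf 1_{(-\infty,x)}\mu'''\bigr)\dd y .
\]
The function $\Lambda(\mathbf 1_{(-\infty,x)}\mu''')(y)$ vanishes for $y>x+1$. By \eqref{eq:size} and \eqref{eq:mu}, it is bounded by $C\sigma\mu(y)(1+|x-y|^{-\alpha})$. Consequently
\[
\frac{|W(x)|}{\mu(x)^{1/2}}\le C\sigma\int_{-\infty}^{x+1}e^{-(x-y)/(2B)}\bigl(1+|x-y|^{-\alpha}\bigr)\mu(y)^{1/2}|w(y)|\dd y .
\]
Young's convolution inequality now gives $|\int\rho W|\le C\sigma\|\rho\|\|w\|\le C\Err$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
Take $v=\frac32c$. Twice the left side of \eqref{eq:mono} is
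\[
X=2\dot E_0-\frac43v\dot M-2vE_0+\frac43v^2M+\frac{3\alpha}2(\dot I-vI).
\]
We combine $-vI$ with the double integral in \eqref{eq:dI}. By \eqref{eq:mu},
\[
\mu'''\rho-v\mu''w\ge-\frac{v^2(\mu'')^2}{2\mu'''}\ge-\frac{v^2}2(1+C\sigma)\mu',
\]
and so
\[
\int\rho(x)\int_{-\infty}^x\mu'''\rho\dd y\dd x-vI\ge-\frac{v^2}4(1+C\sigma)\|w\|^2 .
\]
Lemma \ref{lem:deriv} then gives
\begin{align*}
X\ge{}&\int\mu''\Bigl((1+\alpha)p^2-\Bigl(2-\frac\alpha2\Bigr)p\rho+\Bigl(1+\frac\alpha2\Bigr)\rho^2\Bigr)+\int\mu'vw\Bigl(\frac{5+2\alpha}3p-\frac{14}9\rho\Bigr)\\
&+\Bigl(\frac23-\frac{3\alpha}8\Bigr)\int\mu v^2w^2-\frac{3\alpha}2\int\mu''wJ(w)-C\sigma G^2-C\Err .
\end{align*}
By \eqref{eq:mu}, $\mu'vw=\mu''r(1+O(\sigma))$ and $\mu v^2w^2=\mu''r^2(1+O(\sigma))$. The first three terms therefore add up to $\int\mu''Q(p,\rho,r)+O(\sigma G^2)$. For small $\sigma$, Lemma \ref{lem:weighted} yields
\[
X\ge(\delta_1-C\sigma)G^2-C\Err\ge\tfrac12\delta_1G^2-C\sigma^2\|w\|^2 .
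\]
Since $G^2\ge v^2\|w\|^2$ and $\|w\|^2=2M$, this proves \eqref{eq:mono}.
\end{proof}

We shall use the proposition through the following bounds. Their constants do not depend on any norm of $w$.

\begin{corollary}\label{cor:riccati}
There is $K=K(\alpha,B)$ such that the following holds if $\sigma\le\sigma_0$.
\begin{itemize}
\item[(i)] For $0\le t<S$ we have $E(t)\le K\bigl(\sigma+\frac1{S-t}\bigr)M(t)$.
\item[(ii)] Let $0<S_0<S$ and $c=2K\bigl(\sigma+\frac1{S-S_0}\bigr)$. Then, for $0\le t\le S_0$,
\[
M(t)\le2e^{3ct/2}\bigl(M(0)+c^{-1}|E(0)|\bigr).
\]
\end{itemize}
\end{corollary}
\begin{proof}
Choose $K\ge2/\delta$ with $\delta K^2\ge2C_0$, and let $R=E/M\in C^1[0,S]$. At any time when $R\ge0$ we may take $c=R$ in \eqref{eq:mono}. This gives
\[
\dot R\ge\delta R^2-C_0\sigma^2 .
\]
If $R(t)>K\sigma$, then $R$ increases on $[t,S]$ and satisfies $\dot R\ge\frac\delta2R^2$ there. Integrating, we get $1/R(t)\ge\frac\delta2(S-t)$. This proves (i).

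For the constant $c$ in (ii), the right side of \eqref{eq:mono} is nonnegative. Hence $e^{-3ct/2}(cM-E)$ is nonincreasing. By (i) we have $cM-E\ge\frac c2M$ on $[0,S_0]$, and (ii) follows.
\end{proof}

\section{The case of negative energy}\label{sec:energy}
We now view a solution of negative energy on a very long length scale. On that scale the drift and the size of the dispersion are small, and initially $E/M$ is close to minus the energy divided by the mass.

\begin{proof}[Proof of Theorem \ref{thm:energy}]
By Theorem \ref{thm:local} it suffices to show that $T(u_0)<\infty$. Suppose that the solution $u$ is global. Let
\[
R_0=-\frac{2H(u_0)}{\|u_0\|_{L^2}^2}>0,
\]
and fix $S>K/R_0$, where $K=K(\alpha,1)$. The function $u_n(t,x)=u(nt,nx)$ solves
\[
\partial_tu_n+u_nu_n'=n^{-\alpha}|D|^\alpha u_n'
\]
on $[0,S]$, and $u_n(0)$ is bounded in $L^2$. Let $\chi\in C_0^\infty(-1,1)$ equal $1$ near $0$. Since $u_0$ is a Schwartz function, $z_n^0=(1-\chi)u_n(0)$ tends to $0$ in $H^3$. Lemma \ref{lem:split} with $\bar z=0$ provides solutions $w_n$ of \eqref{eq:w} on $[0,S]$ with
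\[
w_n(0,x)=\chi(x)u_0(nx).
\]
They satisfy the assumptions of Section \ref{sec:mono} with $\Phi=x$, $B=1$, $\nu=n^{-\alpha}$ and $\sigma=\sigma_n\to0$. By Corollary \ref{cor:riccati} (i),
\begin{equation}\label{eq:contra}
\limsup_{n\to\infty}\frac{E(0)}{M(0)}\le\frac KS<R_0 .
\end{equation}

We now compute this limit. Let $g_n(x)=\chi(x/n)u_0(x)$, so that $g_n\to u_0$ in $H^1$ and $e^{x/n}g_n\to u_0$ in $L^2$. Recall that $\Lambda_n-n^{-\alpha}|D|^\alpha$ has norm at most $2\sigma_n$ on $L^2$. A change of variables gives
\begin{align*}
nM(0)&=\frac12\int e^{x/n}g_n^2\to\frac12\|u_0\|_{L^2}^2,\\
nE_0(0)&=\int e^{x/n}g_n\Bigl(\frac16g_n^2-\frac12|D|^\alpha g_n\Bigr)+O(\sigma_n)\to-H(u_0).
\end{align*}
Moreover, $|I(0)|\le C\|w_n(0)\|_{L^1}\|w_n(0)\|_{L^2}^2=O(n^{-2})$. Thus $E(0)/M(0)\to R_0$, which contradicts \eqref{eq:contra}.
\end{proof}

\section{The lifespan of large solutions}\label{sec:large}
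Let $m$ and $\phi$ be as in Theorem \ref{thm:large}, and put $T_B=1/\max(-\phi')$ and $\varepsilon=1/A$. If $u$ is the solution with datum $A\phi$, then $u^\varepsilon(t,x)=\varepsilon u(\varepsilon t,x)$ solves
\begin{equation}\label{eq:eps}
\partial_tu^\varepsilon+u^\varepsilon\partial_xu^\varepsilon=\varepsilon L(\partial_xu^\varepsilon),\qquad u^\varepsilon(0)=\phi .
\end{equation}
Its lifespan is $T_\varepsilon=A\,T(A\phi)$, so we must show that $T_\varepsilon\to T_B$.

We first prove that, if the solutions stay smooth, then in the limit $\varepsilon\to0$ nothing crosses a Burgers characteristic from the left. We then show that after the time $T_B$ this is incompatible with the conservation law \eqref{eq:eps}.

\begin{lemma}\label{lem:front}
Let $\bar z\in C([0,t_1];H^\infty)$ be a solution of the Burgers equation with $\bar z(0)=\phi$ on $[a_1,\infty)$. Suppose that $\varepsilon_n\to0^+$ and $T_{\varepsilon_n}>t_1$. Then, for all $a>a_1$ and $0<t_0<t_1$,
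\[
\lim_{n\to\infty}\ \sup_{0\le t\le t_0}\int_{a+t\phi(a)}^\infty|u^{\varepsilon_n}-\bar z|^2\dd x=0 .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:stab} we may assume that $\bar z(0)\neq\phi$. Let $Y(t,x)=x-t\bar z(t,x)$ be the starting point of the characteristic through $(t,x)$. Then $\partial_tY+\bar zY'=0$, all spatial derivatives of $Y$ of positive order are bounded, and $B^{-1}\le Y'\le B$ for some $B$. The region of integration is $\{Y\ge a\}$.

Fix a small $\ell>0$. Below, $C$ is independent of $\ell$ and $n$. The functions $u^{\varepsilon_n}(\ell t,\ell x)$ solve the equation of Lemma \ref{lem:split} up to the time $S=t_1/\ell$, with $\nu_n=\varepsilon_n\ell^{-\alpha}$ and the symbol $\ell^\alpha m(\xi/\ell)$. This symbol again satisfies \eqref{eq:symbol}. We apply that lemma with the Burgers solution $\bar z(\ell t,\ell x)$ and with $z_n^0(x)=\bar z(0,\ell x)$. As the weight we take
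\[
\Phi(t,x)=\ell^{-1}\bigl(Y(\ell t,\ell x)-a_1\bigr).
\]
Note that $\partial_t\Phi+z_n\Phi'=(z_n-\bar z(\ell t,\ell x))\Phi'$. By \eqref{eq:split}, the assumptions of Section \ref{sec:mono} hold with $\sigma=C\ell$ once $n$ is large, depending on $\ell$. We take $\ell$ so small that $\sigma\le\sigma_0$.

At $t=0$ we have $\Phi=x-a_1/\ell$. The function $w_n(0)$ is supported in $\{\Phi\le0\}$ and is bounded in $W^{1,\infty}$ uniformly in $\ell$. Hence $M(0)+|E(0)|\le C$. We apply Corollary \ref{cor:riccati} (ii) with $S_0=t_0/\ell$. Its constant $c$ is a fixed multiple of $\ell$, so $M\le C/\ell$ on $[0,S_0]$. In the original variables this says that
\[
\int e^{(Y(t,x)-a_1)/\ell}\,|w_n(t/\ell,x/\ell)|^2\dd x\le C,\qquad0\le t\le t_0 .
\]
Using \eqref{eq:split} once more, we conclude that
\[
\limsup_{n\to\infty}\ \sup_{0\le t\le t_0}\int_{\{Y\ge a\}}|u^{\varepsilon_n}-\bar z|^2\dd x\le Ce^{-(a-a_1)/\ell}.
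\]
Now let $\ell\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Lemma \ref{lem:stab} gives $\liminf_{\varepsilon\to0}T_\varepsilon\ge T_B$. Suppose, for a contradiction, that $T_{\varepsilon_n}>T_1>T_B$ along a sequence $\varepsilon_n\to0$.

By Sard's theorem there is $t_0\in(T_B,T_1)$ such that $-1/t_0$ is a regular value of $\phi'$. Since $\min\phi'<-1/t_0$ and $\phi'$ vanishes at infinity, there is a largest $a_0$ with $\phi'(a_0)=-1/t_0$. Then $\phi'>-1/t_0$ on $(a_0,\infty)$, and $\phi''(a_0)>0$. Consider
\[
\Delta(a,b)=\int_b^a\Bigl(\phi(x)-\phi(a)+\frac{x-a}{t_0}\Bigr)\dd x .
\]
For $a=a_0$ the integrand is $\frac12\phi''(a_0)(x-a_0)^2+O(|x-a_0|^3)$. So we can fix first $b<a_0$ and then $a>a_0$ such that $\Delta(a,b)>0$. With $v_1=\phi(a)$ and $v_2=v_1+(a-b)/t_0$, this reads
\begin{equation}\label{eq:Delta}
\Delta(a,b)=\int_b^a\phi\dd x+\frac{t_0}2(v_1^2-v_2^2)>0 .
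\end{equation}

Fix $a_1\in(a_0,a)$. There is $z_0\in H^\infty$ with $z_0=\phi$ on $[a_1,\infty)$ and $\inf z_0'>-1/t_0$. To construct it, let $0\le\chi\le1$ be smooth, equal to $1$ on $[a_1,\infty)$ and to $0$ in a neighbourhood of $(-\infty,a_0]$. Take the primitive of $\chi\phi'$ that equals $\phi$ on $[a_1,\infty)$. It is constant on $(-\infty,a_0]$, and we bring it to zero there with a slowly varying cutoff. The Burgers solution $\bar z$ with datum $z_0$ is smooth on $[0,t_1]$ for some $t_1\in(t_0,T_1)$. Thus Lemma \ref{lem:front} applies.

Write $u=u^{\varepsilon_n}$. For $0<y<\eta$, consider the lines $x_1(t)=a+y+v_1t$ and $x_2(t)=b+y+v_2t$, which meet at $t=t_0$. By \eqref{eq:eps},
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int_{x_2}^{x_1}u\dd x
&=\Bigl(v_1u-\frac{u^2}2+\varepsilon_nLu\Bigr)(t,x_1)-\Bigl(v_2u-\frac{u^2}2+\varepsilon_nLu\Bigr)(t,x_2)\\
&\ge\frac{v_1^2-v_2^2}2-\frac12\bigl(u(t,x_1)-v_1\bigr)^2+\varepsilon_n\bigl(Lu(t,x_1)-Lu(t,x_2)\bigr).
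\end{align*}
We integrate over $0\le t\le t_0$, and then in $y$ against a function $0\le\psi\in C_0^\infty(0,\eta)$ with $\int\psi=1$. The terms containing $L$ contribute at most $2\varepsilon_nt_0\|L\psi\|_{L^2}\|\phi\|_{L^2}$ in absolute value, which tends to zero. By \eqref{eq:Delta} and Lemma \ref{lem:front}, we obtain in the limit $n\to\infty$
\[
\Delta(a,b)-2\eta\|\phi\|_{L^\infty}\le\frac12\int_0^{t_0}\!\!\int\bigl(\bar z(t,a+y+v_1t)-v_1\bigr)^2\psi(y)\dd y\dd t .
\]
Since $\bar z(t,a+v_1t)=v_1$, the right side is $O(\eta^2)$. For small $\eta$ this contradicts \eqref{eq:Delta}. Hence $\limsup_{\varepsilon\to0}T_\varepsilon\le T_B$, and the theorem follows.
\end{proof}

\end{document}
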